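\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pri}{Pr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Hc}{H_{\mathrm c}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\title{Bounded cross-ratio cocycles and groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the bounded functions of complex cross ratios that are additive in
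the manner of ideal hyperbolic volume. Modulo coboundaries, we find that the
Bloch--Wigner dilogarithm is the only one, however many points are used. More
generally, we prove that continuous bounded cohomology equals continuous
cohomology, in all degrees, for every simple Lie group of real rank one with
finite centre. This is the rank one case of Monod's conjecture, for which
earlier results stop at degree four. For real hyperbolic space we then obtain
the same isomorphism with coefficients in any irreducible unitary
representation, in every degree at least three. The proof replaces an arbitrary
simplex by simplices that are small or almost collinear, and separates the two
horospherical directions by means of a quartic Casimir operator. Applications
include the stability of all the higher cross-ratio equations and the bounded
cohomology of $S$-arithmetic subgroups of $\SL_2$ below twice the rank.
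\end{abstract}

\section{The cocycle model}
Let $Z_0,Z_1,\ldots$ be independent uniform points of the Riemann sphere. For
$n\geq3$, a M\"obius-invariant measurable function of $Z_0,\ldots,Z_n$ is a
function of $n-2$ cross ratios. Write $\mathcal B^n$ for the essentially
bounded real invariant functions of $n+1$ points, and put
\begin{equation}\label{eq:delta}
 \delta f(z_0,\ldots,z_{n+1})
 =\sum_{i=0}^{n+1}(-1)^if(z_0,\ldots,\widehat{z_i},\ldots,z_{n+1}).
\end{equation}
We call $f$ a cocycle if $\delta f=0$. The basic example is the signed volume
of an ideal tetrahedron, which is the Bloch--Wigner function $D$ of the cross
ratio. For this function $\delta f=0$ is the five-term relation. Marshall and
Martin \cite{MM} determine the law of the cross ratio and compute from it the
mean of $|D|$. We ask whether any other bounded statistic is additive in this
way, apart from the coboundaries $\delta g$ with $g\in\mathcal B^{n-1}$.
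For a cocycle $f$, the average $g=\mathbb E f(Z_0,\,\cdot\,)$ does satisfy
$\delta g=f$. However, in general it is invariant only under rotations.

\medskip
The question belongs to a wider setting. Throughout, $G$ is a connected simple
Lie group of real rank one with finite centre, and $X$ is its symmetric space,
scaled to have curvature at most $-1$. The coefficients $(\pi,V)$ are of one of
two kinds:
\begin{enumerate}
\item[(A)] $V=\R$ with the trivial action;
\item[(B)] $X$ is real hyperbolic space $\Hy^d$, $d\geq2$, of curvature $-1$,
and $V$ is any irreducible unitary representation of $G$.
\end{enumerate}
A \emph{cochain} of degree $n$ is a Borel map $f:X^{n+1}\to V$ with
$f(g\sigma)=\pi(g)f(\sigma)$. We write $|\cdot|$ for the norm of $V$ and
$\|f\|=\sup|f|$. With the differential \eqref{eq:delta}, the continuous cochains
compute $\Hc^*(G,V)$ \cite[III.2.3]{Gui}, and the bounded continuous ones compute
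$\Hcb^*(G,V)$ \cite[7.4.10]{MonodBook}. Inclusion gives the \emph{comparison map}
\begin{equation}\label{eq:comparison}
 \Hcb^n(G,V)\longrightarrow\Hc^n(G,V).
\end{equation}

The right side is classical. By van Est's theorem it is the cohomology of the
finite-dimensional complex of equivariant $V$-valued forms on $X$ \cite{BW}, and
a form gives a cocycle by integration over geodesic simplices
\cite{Dupont,Gui}. Such a form has constant norm, and geodesic simplices of a
given dimension $n\geq2$ have bounded volume \cite{IY}. Thus
\eqref{eq:comparison} is onto for $n\geq2$, and the problem is injectivity.

\medskip
Monod's conjecture \cite[Problem A]{MonodICM} asserts that
\eqref{eq:comparison} is an isomorphism for $V=\R$ and every connected
semisimple Lie group with finite centre. It is recorded in \cite{Flatmates} as
open for every noncompact group. Degree two is due to Burger and Monod
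\cite{BM1}. In rank one, degree three is known for $\SL_2(\C)$ \cite{Bloch}, for
$\SL_2(\R)$ \cite{BM2}, and for the real and complex hyperbolic groups
\cite{Pieters,BS}. Hartnick and Ott \cite{HO} settled degree four for
$\SL_2(\R)$, and Bucher and Savini \cite{BS} did so for $\SO_0(d,1)$. In higher
degrees, Ott \cite{Ott} proved that certain classes of $\SL_2(\R)$ vanish.
Unitary coefficients are studied in low degree in \cite{BM2}.

Theorem~\ref{thm:main} states that \eqref{eq:comparison} is an isomorphism for
all $n$ in case (A), and for all $n\geq3$ in case (B). Consequences are drawn in
Section~\ref{sec:applications}.

Our starting idea is that of Bucher and Monod \cite{BuM}, who compute bounded
cohomology on a tree from the tuples lying on a geodesic; see \cite{Flatmates}
for buildings. Bounded fillings in negative curvature go back to Mineyev
\cite{Mineyev}. In $X$ the reduction to geodesics is only approximate, and small
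simplices must be kept as well. We show that the error is exponentially small
while the cost of the small simplices is polynomial. An iteration then removes
the error.

\medskip
In Sections~\ref{sec:local}--\ref{sec:main} we fix $n\geq3$ and a continuous
cocycle $c$ of degree $n$ such that
\begin{equation}\label{eq:standing}
 \|c\|\leq1,\qquad [c]=0\ \text{ in }\Hc^n(G,V).
\end{equation}
The letter $C$ denotes constants depending only on $G$, $V$ and $n$. Tuples of
points carry the maximum metric.

\section{A local primitive of polynomial size}\label{sec:local}

\subsection{Prisms and smoothing}
A chain is a finite signed sum of ordered tuples, with the usual boundary
$\partial$. A $0$-cycle is required to have coefficient sum zero. Write $o*z$
for the chain obtained by placing $o$ in front of each tuple of $z$, so that
$\partial(o*z)=z$ for a cycle $z$. For maps $q,q':X\to X$ the prism
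\[
 \Pri(q,q')(y_0,\ldots,y_k)
 =\sum_{i=0}^k(-1)^i(qy_0,\ldots,qy_i,q'y_i,\ldots,q'y_k)
\]
satisfies $\partial\Pri+\Pri\partial=q'-q$. Hence, if $q_0$ is the constant map
with value $o$ and $q_J$ is the identity, every cycle $z$ is the boundary of
\begin{equation}\label{eq:fill}
 F(z)=o*q_0z+\sum_{j=1}^J\Pri(q_{j-1},q_j)z.
\end{equation}

Suppose that a sequence $q_0,\ldots,q_J$ with $o=x_0$ is attached to each tuple
$\sigma=(x_0,\ldots,x_k)$. Induction on $k$ defines a chain map by
\begin{equation}\label{eq:chainmap}
 \phi(x_0)=x_0,\qquad \phi\sigma=F(\phi\partial\sigma).
\end{equation}
For any chain map $\phi$ that sends points to points, the recursion
\begin{equation}\label{eq:homotopy}
 h\sigma=x_0*(\sigma-\phi\sigma-h\partial\sigma)
\end{equation}
gives $\partial h+h\partial=1-\phi$. In particular
$f-f\circ\phi=\delta(f\circ h)$ for a cocycle $f$ of positive degree. We never
cancel terms in these recursions. Thus $\phi\sigma$ and $h\sigma$ are lists of
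signed tuples whose vertices are functions of $\sigma$.

Fix a smooth probability kernel $\kappa(x,y)$ on $X$ that depends only on
$d(x,y)$ and vanishes for $d(x,y)\geq1$. Put
\[
 Sf(x_0,\ldots,x_k)=\int f(y_0,\ldots,y_k)\prod_i\kappa(x_i,y_i)\dd y_i.
\]
This operator commutes with $\delta$ and has norm at most one. The derivatives
of $Sf$ of any fixed order are bounded by a constant times $\|f\|$. Averaging
the prism between $(x_i)$ and $(y_i)$ gives a bounded operator $T$, preserving
continuity, with
\begin{equation}\label{eq:smoothing}
 S-1=\delta T+T\delta.
\end{equation}
We write $\tilde c=Sc$.

\subsection{Subdivision}
\begin{lemma}[Local primitive]\label{lem:local}
For each $\Delta\geq1$ there is a cochain $u$ of degree $n-1$, defined on the
tuples of diameter at most $\Delta$, with $\delta u=\tilde c$ on such tuples.
Its norm and its Lipschitz constant are at most $C\Delta^{n-1}$.
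\end{lemma}
\begin{proof}
The continuous cochains of a given degree form a Fr\'echet space, the seminorms
being the suprema over tuples of bounded diameter. These are finite because such
tuples form a compact set modulo $G$. The coboundaries of degree $n$ have finite
codimension among the cocycles, so they form a closed subspace. By
\eqref{eq:standing} and the open mapping theorem, $c=\delta u_0$ with
$|u_0|\leq C$ on tuples of diameter at most $n+2$. Then $\delta Su_0=\tilde c$.
On the convex set of tuples of diameter at most $n$, the cochain $Su_0$ is
bounded by $C$ and is $C$-Lipschitz.

Let $J=\lceil\Delta\rceil$, and let $q_jy$ be the point a fraction $j/J$ of the
way from $o$ to $y$. Denote by $\psi$ and $h$ the maps \eqref{eq:chainmap} and
\eqref{eq:homotopy} for this choice. By convexity of the distance function,
$q_jy$ is a $1$-Lipschitz function of $(o,y)$. So every vertex of $\psi\sigma$
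or $h\sigma$ is a $1$-Lipschitz equivariant function of $\sigma$, and it lies in
the convex hull of $\sigma$.

If $\diam\sigma\leq\Delta$, then $d(q_{j-1}y,q_jy)\leq1$ on that hull. By
induction, in degree $k\leq n$ the tuples of $\psi\sigma$ have diameter at most
$k$, and both $\psi\sigma$ and $h\sigma$ have at most $CJ^k$ terms. Take
$u=(Su_0)\circ\psi+\tilde c\circ h$. Then
$\delta u=\tilde c\circ\psi+(\tilde c-\tilde c\circ\psi)=\tilde c$, and the
bounds follow term by term.
\end{proof}

\section{Reduction to small and almost collinear simplices}
Let $Y(\Delta,\varepsilon)$ be the set of tuples which either have diameter at
most $\Delta$ or lie within distance $\varepsilon$ of some complete geodesic.
For a base point $o$ write
\[
 |x|=d(o,x),\qquad (x|y)_o=\tfrac12\bigl(|x|+|y|-d(x,y)\bigr).
\]
For $0\leq r\leq\infty$, let $p_rx$ be the point of $[o,x]$ at distance
$\min(r,|x|)$ from $o$.

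Consider a triangle $oxy$ in $\Hy^2$ with angle $\theta$ at $o$, and put
$m=(x|y)_o$. The half-angle formula gives
\[
 \sin^2\frac\theta2
 =\frac{\sinh(|x|-m)\sinh(|y|-m)}{\sinh|x|\sinh|y|}\leq e^{-2m}.
\]
Also $\sinh\frac12d(p_rx,p_ry)=\sinh r\sin\frac\theta2$ for $r\leq m$. By
comparison, in $X$ we therefore have
\begin{equation}\label{eq:thin}
 d(p_rx,p_ry)\leq e^{r-(x|y)_o},\qquad 0\leq r\leq(x|y)_o.
\end{equation}
Two applications of \eqref{eq:thin} and the triangle inequality yield
\begin{equation}\label{eq:gromov}
 (y|y')_o\geq\min\{(x|y)_o,(x|y')_o\}-1.
\end{equation}

\begin{lemma}[Sliding towards a point]\label{lem:slide}
Let $\Delta\geq1$ and $\tau\in Y(\Delta,\varepsilon)$. Let $m$ be the minimum of
$(x|y)_o$ over all vertices $x,y$ of $\tau$, possibly equal. Suppose that
$0\leq r\leq r'\leq\infty$ and that the open interval $(r,r')$ contains neither
of the numbers $m\pm2\Delta$. Then every tuple with vertices in
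$p_r\tau\cup p_{r'}\tau$ belongs to $Y(9\Delta,\varepsilon+e^{1-2\Delta})$.
\end{lemma}
\begin{proof}
Let $s$ stand for either $r$ or $r'$. There are three possible positions of the
interval.

If $r'\leq m-2\Delta$, fix a vertex $y$ of $\tau$. By \eqref{eq:thin}, every
$p_sx$ is within $e^{-2\Delta}$ of the segment $[o,y]$.

If $m-2\Delta\leq r\leq r'\leq m+2\Delta$, put $s_0=\max(0,m-2\Delta)$. The set
$p_{s_0}\tau$ has diameter at most $1$, and $d(p_sx,p_{s_0}x)\leq4\Delta$. The
diameter in question is thus at most $8\Delta+1\leq9\Delta$.

Suppose finally that $r\geq m+2\Delta$. If $\diam\tau\leq\Delta$, then each
vertex has $|x|\leq m+3\Delta/2$, and so $p_s\tau=\tau$. Otherwise $\tau$ is
within $\varepsilon$ of a geodesic $\ell$. Let $x$ be a vertex moved by $p_s$.
By \eqref{eq:gromov} some vertex $y$ has $(x|y)_o\leq m+1$. Hence
\[
 d(x,p_sx)=|x|-s\leq|x|-(x|y)_o+1-2\Delta=(o|y)_x+1-2\Delta.
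\]
Now \eqref{eq:thin}, with base point $x$, places $p_sx$ within $e^{1-2\Delta}$ of
$[x,y]$. By convexity that segment is within $\varepsilon$ of $\ell$.
\end{proof}

\begin{proposition}[Reduction of simplices]\label{prop:reduction}
For all sufficiently large $R$ there is an equivariant chain map $\phi$, with
homotopy $h$ as in \eqref{eq:homotopy}, having the following properties in
degrees at most $n$. The vertices of $\phi\sigma$ and $h\sigma$ are continuous
functions of $\sigma$. Both chains have at most $C$ terms, independently of $R$.
Every tuple of $\phi\sigma$ lies in $Y(9^nR,e^{-R})$.
\end{proposition}
\begin{proof}
We arrange inductively that, in degree $k$, the tuples of $\phi\sigma$ lie in
$Y(9^kR,ke^{1-2R})$. This is clear for $k=0$.

For $\sigma=(x_0,\ldots,x_k)$ put $o=x_0$ and $\Delta=9^{k-1}R$. Each term
$\tau$ of $\phi\partial\sigma$ determines a number $m_\tau$ as in
Lemma~\ref{lem:slide}. List all the numbers $\max(0,m_\tau\pm2\Delta)$ in
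increasing order, with repetitions, as $r_1\leq\dots\leq r_{J-1}$. Put $r_0=0$
and $r_J=\infty$, and use $q_j=p_{r_j}$ in \eqref{eq:fill} and
\eqref{eq:chainmap}. The lemma applies to every term $\tau$ and every interval
$(r_{j-1},r_j)$, which completes the induction.

The number $J$ is one more than twice the number of terms of
$\phi\partial\sigma$, so all the counts depend only on $k$. The radii are
continuous invariant functions of $\sigma$, which gives continuity and
equivariance. Lastly $ne^{1-2R}\leq e^{-R}$ for large $R$.
\end{proof}

\section{Primitives along a geodesic}
Fix a unit-speed geodesic $\ell:\R\to X$. Let $a_s$ be the transvection with
$a_s\ell(t)=\ell(t+s)$, let $A=\{a_s\}$, and let $M$ be the pointwise stabilizer
of $\ell$. Since $G$ is transitive on unit tangent vectors, it is transitive on
geodesics and contains an element $w$ with $w\ell(t)=\ell(-t)$. The stabilizer
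of the set $\ell(\R)$ is $MA\cup wMA$.

In case (B) we use the upper half-space, with $\ell(t)=(0,e^t)$. For
$x\in\R^{d-1}$ let $\nu_x\in G$ be the unipotent element acting as translation
by $x$, and put $\bar\nu_x=w\nu_xw^{-1}$. Then
\begin{equation}\label{eq:displacement}
 d(\nu_x\ell(t),\ell(t))\leq|x|e^{-t},\qquad
 d(\bar\nu_x\ell(t),\ell(t))\leq|x|e^{t}.
\end{equation}

\subsection{Regular cochains}
A \emph{line cochain} is a map $f:\R^{k+1}\to V^M$ with
$f(t+s)=\pi(a_s)f(t)$, where $s$ is added to every entry of $t$. It is
\emph{symmetric} if $f(-t)=\pi(w)f(t)$. We call it \emph{$L$-regular} if it is
bounded by $L$, is $L$-Lipschitz and, in case (B), satisfies
\begin{align}
 |\pi(\nu_x)f(t)-f(t)|&\leq L|x|e^{-\min t},\label{eq:plus}\\
 |\pi(\bar\nu_x)f(t)-f(t)|&\leq L|x|e^{\max t}.\label{eq:minus}
\end{align}
The same terms apply to maps defined only on tuples of diameter at most a given
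number.

Each of \eqref{eq:plus} and \eqref{eq:minus} is preserved by $\delta$, up to a
constant factor, because passing to a face shrinks the interval
$[\min t,\max t]$. By \eqref{eq:displacement}, a cochain on $X$ that is bounded
by $L$ and $L$-Lipschitz restricts to a symmetric $L$-regular line cochain.

Conversely, a symmetric line cochain assigns the well-defined value $\pi(g)f(t)$
to each nonconstant collinear tuple $g\ell(t)$. Regularity makes this value
stable under a change of geodesic.

\begin{lemma}[Change of geodesic]\label{lem:change}
Let $f$ be symmetric and $L$-regular, of degree $n-1$. Suppose that
$\max t-\min t\geq2$ and that $d(g\ell(t_i'),\ell(t_i))\leq\eta$ for all $i$,
where $\eta$ is below a fixed small constant. Then
\[
 |\pi(g)f(t')-f(t)|\leq CL\eta.
\]
\end{lemma}
\begin{proof}
We may reparametrize $g\ell$ by a translation or a reflection without changing
$\pi(g)f(t')$. In case (A), the mutual distances of the $t_i'$ and of the $t_i$
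agree to within $2\eta$. So we can arrange $|t_i'-t_i|\leq C\eta$, and the
Lipschitz bound applies.

In case (B) put $s_0=\min t$ and $s_1=\max t$. By convexity $g\ell$ passes within
$\eta$ of every point of $\ell([s_0,s_1])$. Near $\ell(s_0)$ and near
$\ell(s_1)$ its direction is therefore within $C\eta$ of the vertical. It
follows that its endpoints satisfy
\[
 |\xi_-|\leq C\eta e^{s_0},\qquad |\xi_+|\geq e^{s_1}/(C\eta),
\]
where $\xi_+=\infty$ is allowed. After reparametrizing we may take
$g=\nu_x\bar\nu_y$, with $x=\xi_-$ and
$|y|=|\xi_+-\xi_-|^{-1}\leq C\eta e^{-s_1}$. By \eqref{eq:displacement} this $g$
moves each $\ell(t_i)$ by at most $C\eta$, so $|t'_i-t_i|\leq C\eta$. As $\pi$ is
unitary,
\[
 |\pi(g)f(t')-f(t)|\leq|f(t')-f(t)|+|\pi(\bar\nu_y)f(t)-f(t)|
 +|\pi(\nu_x)f(t)-f(t)|.
\]
Each of the three terms is at most $CL\eta$.
\end{proof}

\subsection{Splitting by the quartic Casimir operator}
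This subsection concerns case (B) only. Let $E$, $X_j$ and $\bar X_j$ be the
generators of $a_s$ and of the coordinate subgroups of $\nu_x$ and $\bar\nu_x$.
Put
\[
 P=-\sum_jX_j^2,\qquad Q=-\sum_j\bar X_j^2.
\]
We use the same letters for their actions on $V$.

\begin{lemma}\label{lem:casimir}
There is a polynomial $p$ of degree at most four, depending on $V$, such that
$QPv=p(E)v$ for every smooth vector $v$ fixed by $M$.
\end{lemma}
\begin{proof}
Identify $\mathfrak g^*$ with $\Lambda^2\R^{d,1}$. Let $e_\pm$ be null vectors
representing the ends of $\ell$, with $\langle e_+,e_-\rangle=1$. The elements
that vanish on $\mathfrak m$ are
\[
 \Xi=\theta\,e_+\wedge e_-+e_+\wedge\xi+e_-\wedge\eta,
 \qquad \theta\in\R,\quad \xi,\eta\in\R^{d-1}.
\]
On them, two $\mathrm O(d,1)$-invariant polynomials take the values
\[
 \langle\Xi,\Xi\rangle=2\,\xi\cdot\eta-\theta^2,\qquad
 \langle\Xi\wedge\Xi,\Xi\wedge\Xi\rangle
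 =4\bigl((\xi\cdot\eta)^2-|\xi|^2|\eta|^2\bigr).
\]
Let $\Omega_2$ and $\Omega_4$ be their symmetrizations, which are central in the
enveloping algebra $\mathcal U$ of $\mathfrak g$.

The polynomials in $(\theta,\xi,\eta)$ invariant under $\mathrm O(d-1)$ are
generated by $\theta$ and the inner products of $\xi$ and $\eta$. The group $A$
scales $\xi$ and $\eta$ inversely. So the invariants of
$\mathrm O(d-1)\times A$ are generated by $\theta$, $\xi\cdot\eta$ and
$|\xi|^2|\eta|^2$, and hence by the restricted symbols of $E$, $\Omega_2$ and
$\Omega_4$.

Take an element of $\mathcal U$ of degree $k$ that is invariant under
$\mathrm O(d-1)\times A$. Subtracting a polynomial in $E,\Omega_2,\Omega_4$ of
degree at most $k$ in $\mathcal U$, we can put its symbol in the ideal generated
by $\mathfrak m$. By complete reducibility, this symbol is also that of an
invariant element of $\mathcal U\mathfrak m$. Subtracting that element lowers
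the degree. By induction, $QP$ is congruent modulo $\mathcal U\mathfrak m$ to a
polynomial in $E,\Omega_2,\Omega_4$ of degree at most four. Now
$\mathcal U\mathfrak m$ annihilates $v$, and $\Omega_2,\Omega_4$ act as scalars
because $V$ is irreducible.
\end{proof}

Write $|v|_4=\sum_{j=0}^4|E^jv|$. By the spectral theorem for the abelian group
$\{\nu_x\}$, the operator $P$ is nonnegative and self-adjoint, and
\begin{equation}\label{eq:spectral}
 |\pi(\nu_x)v-v|\leq|x|\,|P^{1/2}v|.
\end{equation}
The same holds for $Q$ and $\bar\nu_x$. The contraction $\Pi=e^{-P}$ commutes
with $M$.

\begin{lemma}[Horospherical splitting]\label{lem:split}
Let $v\in V^M$ with $|v|_4\leq1$, and put $v^+=\Pi v$ and $v^-=v-\Pi v$. Then
\[
 |Ev^+|\leq C,\qquad |\pi(\nu_x)v^+-v^+|\leq C|x|,\qquad
 |\pi(\bar\nu_x)v^--v^-|\leq C|x|.
\]
\end{lemma}
\begin{proof}
The smooth vectors in $V^M$ form a dense $A$-invariant subspace, so they are
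dense for $|\cdot|_4$ \cite{Poulsen}. We may therefore assume $v$ smooth. We have
\[
 \pi(a_t)e^{-sP}v=\exp(-se^{2t}P)\,\pi(a_t)v.
\]
Each $t$-derivative of $\exp(-se^{2t}P)$ is a fixed bounded function of
$se^{2t}P$. Leibniz's rule gives $|e^{-sP}v|_4\leq C$ for all $s\geq0$, and in
particular the first estimate. The second follows from \eqref{eq:spectral},
since $P^{1/2}e^{-P}$ is bounded.

For the third put $v'=\int_0^1e^{-sP}v\dd s$, so that $v^-=Pv'$ and
$|v'|_4\leq C$. The operator $e^{-sP}$ is a Gaussian average of the
$\pi(\nu_x)$, and $\operatorname{Ad}\nu_x$ is polynomial in $x$. Hence $v'$ is
smooth, and it is fixed by $M$. Lemma~\ref{lem:casimir} gives
\[
 |Qv^-|=|p(E)v'|\leq C.
\]
Thus $|Q^{1/2}v^-|^2=\langle Qv^-,v^-\rangle\leq C$, and \eqref{eq:spectral}
for $Q$ finishes the proof.
\end{proof}

\subsection{The bounded primitive and its matching}
We keep the names $\tilde c$ and $u$ for the restrictions of these cochains to
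$\ell$.

\begin{lemma}\label{lem:mean}
There is a $C$-regular line cochain $\beta$ with $\delta\beta=\tilde c$.
\end{lemma}
\begin{proof}
Let $\mathbf m^+$ and $\mathbf m^-$ be translation-invariant means on the bounded
continuous functions on $\R$, concentrated at $+\infty$ and $-\infty$
respectively. They apply weakly to $V$-valued functions, and the mean lies in
every closed convex set containing the corresponding tail of the function. Put
\[
 \beta^\pm(t)=\mathbf m^\pm_r\,\tilde c(r,t),\qquad
 \alpha(t)=\mathbf m^+_r\mathbf m^-_{r'}\,\tilde c(r,r',t).
\]
By translation invariance these are line cochains, of degrees $n-1$ and $n-2$.
They are bounded by $C$ and are $C$-Lipschitz. The cocycle identity for
$\tilde c$ gives
\[
 \delta\beta^\pm=\tilde c,\qquad \beta^+-\beta^-=\delta\alpha.
\]
In case (A), take $\beta=\beta^+$.

In case (B), $\beta^+$ satisfies \eqref{eq:plus}, because adjoining a large $r$
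to $t$ does not alter the minimum. In the same way $\beta^-$ satisfies
\eqref{eq:minus}. The bounds on the derivatives of $\tilde c$ show that
$|\tilde c(r,r',t)|_4\leq C$. This is a closed convex condition, so
$|\alpha(t)|_4\leq C$. Define
\[
 \alpha^+(t)=\pi(a_{t_0})\,\Pi\,\alpha(t-t_0),\qquad
 \alpha^-=\alpha-\alpha^+.
\]
These line cochains are bounded by $C$, and they are $C$-Lipschitz by the first
estimate of Lemma~\ref{lem:split}. Conjugating the other two estimates by
$a_{t_0}$ gives
\[
 |\pi(\nu_x)\alpha^+(t)-\alpha^+(t)|\leq C|x|e^{-t_0},\qquad
 |\pi(\bar\nu_x)\alpha^-(t)-\alpha^-(t)|\leq C|x|e^{t_0}.
\]
So $\alpha^+$ satisfies \eqref{eq:plus} and $\alpha^-$ satisfies
\eqref{eq:minus}. Now put
\[
 \beta=\beta^+-\delta\alpha^+=\beta^-+\delta\alpha^-.
\]
The first expression shows \eqref{eq:plus} and the second shows
\eqref{eq:minus}.
\end{proof}

\begin{proposition}[Matched primitive]\label{prop:matched}
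Let $\Delta\geq1$, and let $u$ be given by Lemma~\ref{lem:local} for the
diameter $\Delta+2$. There is a symmetric $C\Delta^n$-regular line cochain $f$
such that $\delta f=\tilde c$ on all tuples, and $f=u$ on the tuples of diameter
at most $\Delta$.
\end{proposition}
\begin{proof}
On tuples of diameter at most $\Delta+2$, the difference $z=u-\beta$ is a
$C\Delta^{n-1}$-regular cocycle of degree $n-1\geq2$. We first find a regular
primitive for it.

For $s\in\R/\mathbb Z$ let $[t]_s$ be the largest point of the grid $s+\mathbb Z$
not exceeding $t$. Define $\lambda_s(t_0)=[t_0]_s$. Let $\lambda_s(t_0,t_1)$ be
the sum of the unit grid edges $(j,j+1)$ between $[t_0]_s$ and $[t_1]_s$, with a
minus sign if $t_1<t_0$. Put $\lambda_s=0$ in higher degrees. Since edge sums are
additive, $\lambda_s$ is a chain map. Let $h_s$ be its homotopy
\eqref{eq:homotopy}.

If $\diam t\leq\Delta+1$, the chain $h_st$ has at most $C\Delta$ terms. Its
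vertices are entries of $t$ or grid points in $[\min t-1,\max t]$. On such tuples
set
\[
 \gamma=\int_0^1z\circ h_s\dd s,
\]
in degree $n-2$. The average over $s$ makes $\gamma$ a line cochain. As
$\lambda_s$ vanishes in degree $n-1$, we have $\delta\gamma=z$.

The bound on $|\gamma|$ and the conditions \eqref{eq:plus}--\eqref{eq:minus}
hold term by term, with constant $C\Delta^n$. If $t$ and $t'$ differ by at most
$\eta$, then $[t_i]_s=[t_i']_s$ for all $i$, except for a set of $s$ of measure
at most $n\eta$. Outside that set the two lists correspond, with vertices moved
by at most $\eta$. Hence $\gamma$ is $C\Delta^n$-Lipschitz as well.

Let $\chi$ be the continuous function of $\diam t$ that equals $1$ up to
$\Delta$, equals $0$ from $\Delta+1$ on, and is linear between. Then
$f_0=\beta+\delta(\chi\gamma)$ has all the required properties except possibly
symmetry. Since $\tilde c$ and $u$ are symmetric, so does
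$t\mapsto\pi(w)f_0(-t)$. Take $f$ to be the average of the two.
\end{proof}

\section{The comparison theorem}\label{sec:main}
\begin{lemma}[Approximate primitive]\label{lem:approx}
Let $\Delta\geq3$, and let $\varepsilon$ be below a fixed small constant. There
is a cochain $b$ of degree $n-1$ on $X$ with $\|b\|\leq C\Delta^n$ such that
\[
 |\tilde c(\sigma)-\delta b(\sigma)|\leq C\Delta^n\varepsilon
 \qquad\text{for }\sigma\in Y(\Delta,\varepsilon).
\]
\end{lemma}
\begin{proof}
Take $u$ and $f$ from Proposition~\ref{prop:matched}. If
$\diam\tau\leq\Delta$, put $b(\tau)=u(\tau)$. Otherwise take the first pair of
vertices, in lexicographic order, that realizes the diameter. Project $\tau$ to
the geodesic through this pair, write the projected tuple as $g\ell(t')$, and put
$b(\tau)=\pi(g)f(t')$. This defines a Borel equivariant map of the stated size.

If $\diam\sigma\leq\Delta$, then $\delta b(\sigma)=\tilde c(\sigma)$. In the
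remaining case we may assume, by equivariance, that $\sigma$ is within
$\varepsilon$ of $\ell$. Let $\ell(t)$ be its projection to $\ell$. We claim
that each face $\tau=(y_k)$ of $\sigma$, with corresponding face $t^\tau=(t_k)$
of $t$, satisfies
\begin{equation}\label{eq:face}
 |b(\tau)-f(t^\tau)|\leq C\Delta^n\varepsilon.
\end{equation}

If $\diam\tau\leq\Delta$, then also $\diam t^\tau\leq\Delta$. So
$f(t^\tau)=u(\ell(t^\tau))$, and \eqref{eq:face} is the Lipschitz bound for $u$.

Otherwise let $y_i,y_j$ be the chosen pair. We have
$|t_i-t_j|\geq\diam\tau-2\varepsilon$ and $\diam t^\tau\leq\diam\tau$. Every
$t_k$ is therefore within $2\varepsilon$ of the interval between $t_i$ and
$t_j$. The image of that interval under $\ell$ is within $\varepsilon$ of
$[y_i,y_j]$, so every $y_k$ is within $4\varepsilon$ of $[y_i,y_j]$. It follows
that $g\ell(t')$ is within $5\varepsilon$ of $\ell(t^\tau)$, and
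Lemma~\ref{lem:change} gives \eqref{eq:face}.

Summing over the faces, $\delta b(\sigma)$ is within $C\Delta^n\varepsilon$ of
$\delta f(t)=\tilde c(\ell(t))$. This in turn is within $C\varepsilon$ of
$\tilde c(\sigma)$.
\end{proof}

\begin{theorem}[Bounded cohomology in rank one]\label{thm:main}
Let $G$ be a connected simple Lie group of real rank one with finite centre.
Then the comparison map is an isomorphism
\begin{equation}\label{eq:mainA}
 \boxed{\Hcb^n(G,\R)\cong\Hc^n(G,\R)\qquad\text{for all }n\geq0.}
\end{equation}
If $G$ is locally isomorphic to $\SO(d,1)$, and $V$ is any irreducible unitary
representation of $G$, then it is an isomorphism
\begin{equation}\label{eq:mainB}
 \boxed{\Hcb^n(G,V)\cong\Hc^n(G,V)\qquad\text{for all }n\geq3.}
\end{equation}
\end{theorem}
\begin{proof}
Surjectivity for $n\geq2$ was recalled in Section~1. In \eqref{eq:mainA} both
sides are $\R$ for $n=0$ and vanish for $n=1$, and injectivity for $n=2$ is
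proved in \cite{BM1}. So let $n\geq3$ and let $c$ satisfy \eqref{eq:standing}.

For large $R$, take $\phi$ and $h$ from Proposition~\ref{prop:reduction}. Take
$b$ from Lemma~\ref{lem:approx}, with $\Delta=9^nR$ and $\varepsilon=e^{-R}$.
Put
\[
 c_1=S\bigl((\tilde c-\delta b)\circ\phi\bigr),\qquad
 b_1=S(\tilde c\circ h+b\circ\phi)-T(c+\tilde c).
\]
Both cochains are continuous. The homotopy formula gives
\[
 \tilde c-(\tilde c-\delta b)\circ\phi=\delta(\tilde c\circ h+b\circ\phi),
\]
and \eqref{eq:smoothing} gives $S\tilde c-c=\delta T(c+\tilde c)$. Hence
$c=c_1+\delta b_1$.

The chain $\phi\sigma$ has at most $C$ terms, all in $Y(\Delta,\varepsilon)$.
Consequently
\[
 \|c_1\|\leq CR^ne^{-R},\qquad \|b_1\|\leq CR^n.
\]
Fix $R$, depending only on $G$, $V$ and $n$, so that $\|c_1\|\leq1/2$. Then
$2c_1$ again satisfies \eqref{eq:standing}, and the construction can be repeated.
We obtain continuous cochains $c_k$ and $b_k$ with
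\[
 c=c_k+\delta(b_1+\dots+b_k),\qquad
 \|c_k\|\leq2^{-k},\qquad \|b_k\|\leq C2^{-k}.
\]
The series $\sum b_k$ converges uniformly to a bounded continuous primitive of
$c$.
\end{proof}

The restriction $n\geq3$ in \eqref{eq:mainB} is necessary. For the nontrivial
spherical representations of $\mathrm{PSL}_2(\R)$, Burger and Monod \cite{BM2}
found $\Hcb^2\neq0$, whereas $\Hc^2=0$. In our argument the restriction enters
in Proposition~\ref{prop:matched}, since a cocycle of degree one on the line
need not be a coboundary. We make no claim about unitary coefficients for the
other groups of rank one, or about simple groups of higher rank.

\section{Geometric applications}\label{sec:applications}
The ring $\Hc^*(G,\R)$ is the cohomology ring of the compact dual of $X$
\cite{BW}, and the comparison map is multiplicative. Thus \eqref{eq:mainA} gives
\[
 \Hcb^*(G,\R)=\R[\omega]/(\omega^{k+1}),
\]
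where the degree of $\omega$ and the integer $k$ are as follows.
\[
\begin{array}{c|cccc}
 G&\SO_0(d,1)&\mathrm{SU}(d,1)&\mathrm{Sp}(d,1)&\mathrm F_{4(-20)}\\ \hline
 \deg\omega&d&2&4&8\\
 k&1&d&d&2
\end{array}
\]

\subsection{Cross ratios and the Bloch--Wigner dilogarithm}
We can now answer the opening question, in a form that allows errors.

\begin{proposition}[Stability of the cross-ratio equations]\label{prop:cross}
For each $n\geq4$ there is a constant $C_n$ with the following property. For
every $f\in\mathcal B^n$ there is $g\in\mathcal B^{n-1}$ with
\begin{equation}\label{eq:stability}
 \boxed{\|f-\delta g\|_\infty\leq C_n\|\delta f\|_\infty.}
\end{equation}
In particular, every bounded cocycle of five or more points is a bounded
coboundary.
\end{proposition}
\begin{proof}
The complex $\mathcal B^*$ computes $\Hcb^*(\mathrm{PSL}_2(\C),\R)$, since the
stabilizer of a point of the sphere is amenable \cite[7.5.9]{MonodBook}. By
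Theorem~\ref{thm:main} it is exact in degrees at least four. Hence
$\delta\mathcal B^n$ is closed. The open mapping theorem gives
$f'\in\mathcal B^n$ with $\delta f'=\delta f$ and
$\|f'\|_\infty\leq C_n\|\delta f\|_\infty$. The cocycle $f-f'$ is then of the
form $\delta g$.
\end{proof}

For $n=3$ the same argument gives \eqref{eq:stability} with a multiple of $D$ in
place of $\delta g$. That case already follows from \cite{Bloch} and \cite{BS}.

\subsection{Unitary coefficients and closed hyperbolic manifolds}
The group $\Hc^n(G,V)$ vanishes for $n>d$. For nontrivial irreducible $V$ it also
vanishes for $n=d$, by Poincar\'e duality \cite{BW}. So \eqref{eq:mainB} has the
following consequence for $G=\SL_2(\R)$ and $G=\SL_2(\C)$: among all degrees
$n\geq3$ and all irreducible unitary representations, the only nonzero bounded
classes are the multiples of the Bloch--Wigner class of $\SL_2(\C)$.

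Let $\Gamma$ be a cocompact lattice in $G=\SO_0(d,1)$. A bounded continuous
$\Gamma$-invariant real cocycle $c$ on $X^{n+1}$ gives a bounded $G$-equivariant
cocycle with values in $L^2(\Gamma\backslash G)$, namely
$\hat c(\sigma)(\Gamma g)=c(g\sigma)$.

\begin{proposition}[Spectral components]
If $n\geq3$ and $c$ is trivial in $H^n(\Gamma,\R)$, then the projection of
$\hat c$ to each irreducible summand of $L^2(\Gamma\backslash G)$ has a bounded
primitive.
\end{proposition}
\begin{proof}
Write $c=\delta u$ with $u$ continuous and $\Gamma$-invariant. By compactness of
$\Gamma\backslash G$, the cochain $\hat u$ is a continuous primitive of
$\hat c$. Project to the summand and apply \eqref{eq:mainB}.
\end{proof}

For a closed surface the hypothesis holds for every bounded class of degree
three. These classes form an infinite-dimensional space \cite{Soma}, yet none of
them is detected by a single spectral component.

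\subsection{Products and arithmetic groups}
\begin{proposition}\label{prop:product}
The isomorphism \eqref{eq:mainA} holds for every finite product of connected
simple Lie groups of real rank one with finite centre.
\end{proposition}
\begin{proof}
Write the product as $G_1\times G'$, with $G_1$ simple, and argue by induction.
The spaces $\Hcb^q(G_1,\R)$ are finite dimensional and therefore Hausdorff. In
this situation the Hochschild--Serre spectral sequence of
\cite[\S12.2]{MonodBook} has
\[
 E_2^{p,q}=\Hcb^p(G',\R)\otimes\Hcb^q(G_1,\R).
\]
By the K\"unneth formula for continuous cohomology, the bounded cohomology of the
product has dimension at most that of its continuous cohomology, in each degree.
Products of bounded classes show that the comparison map is onto.
\end{proof}

\begin{proposition}[$S$-arithmetic groups]
Let $K$ be a number field with $r_1$ real and $r_2$ complex places. Let $\Sigma$
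be a finite set of places containing these, and let $\mathcal O_\Sigma$ be the
ring of $\Sigma$-integers. For $n<2|\Sigma|$, the dimension of the bounded
cohomology group $H^n_{\mathrm b}(\SL_2(\mathcal O_\Sigma),\R)$ is the
coefficient of $t^n$ in
\begin{equation}
 \boxed{(1+t^2)^{r_1}(1+t^3)^{r_2}.}
\end{equation}
\end{proposition}
\begin{proof}
Monod \cite{Flatmates} proves that, for $n<2|\Sigma|$, this group is isomorphic
to $\Hcb^n\bigl(\SL_2(\R)^{r_1}\times\SL_2(\C)^{r_2},\R\bigr)$. Apply
Proposition~\ref{prop:product}, noting that the compact dual is
$(S^2)^{r_1}\times(S^3)^{r_2}$.
\end{proof}

\end{document}
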